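\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\F{\mathbb F}\def\K{\mathbb K}
\def\bG{\mathbf G}\def\bU{\mathbf U}\def\bH{\mathbf H}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cO{\mathcal O}
\def\fg{\mathfrak g}\def\fn{\mathfrak n}\def\fc{\mathfrak c}
\def\rA{\mathrm A}\def\rB{\mathrm B}\def\rC{\mathrm C}\def\rD{\mathrm D}
\def\rE{\mathrm E}\def\rF{\mathrm F}\def\rG{\mathrm G}
\def\Irr{\operatorname{Irr}}\def\rk{\operatorname{rk}}\def\tr{\operatorname{tr}}
\def\cd{\operatorname{cd}}\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}\def\GU{\operatorname{GU}}
\def\Sp{\operatorname{Sp}}\def\SO{\operatorname{SO}}

\title[Characters of Sylow $p$-subgroups in arbitrary rank]{On the number and the degrees of the characters of Sylow $p$-subgroups of finite Chevalley groups of arbitrary rank}
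\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a Sylow $p$-subgroup of a finite Chevalley group over $\F_q$, with $q$ a power of $p$. We determine the order of growth of $|\Irr(U)|$ in $q$ for all types when $p$ is good, and up to an error linear in the rank in the exponent when $p$ is bad. For the unitriangular group $U_n(q)$ we solve Higman's asymptotic problem: the number of irreducible characters is $q^{n^2/12+O(n^{3/2})}$ for every $q$, and for $n\ge8$ it is asymptotic to $\frac{n}{\gcd(n,6)}q^{\lfloor n(n+6)/12\rfloor}$ as $q\to\infty$. We also prove Malle's conjecture on the character degrees of $U$.
\end{abstract}

\maketitle

\section{Introduction}

The Sylow subgroups of finite Chevalley groups in defining characteristic have a simple presentation, yet their characters are understood only in small rank. Let $G$ be such a Chevalley group over $\F_q$, where $q$ is a power of $p$. Let $\Phi$ be its root system, of rank $r$ and with $N$ positive roots. We fix a Sylow $p$-subgroup $U$ of $G$ and put $k(U):=|\Irr(U)|$.

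Le, Magaard and Paolini \cite[Theorem 1.2]{LMP19} parametrized $\Irr(U)$ for $G=\rF_4(q)$ with $q$ even. They deduced that $k(U)=2q^8+4q^7+\cdots$, and that $G$ satisfies a conjecture of Malle on the degrees in $\Irr(U)$. Their method is algorithmic and treats one root system at a time. In this work we address the number of characters and Malle's conjecture in \emph{arbitrary} rank, without parametrizing $\Irr(U)$.

Let $N_j$ be the number of positive roots whose height is divisible by $j$, and define
$$\nu:=N-N_2-N_3.$$
Its values are listed in Table \ref{tab:nu}. In type $\rF_4$ we find the exponent $8$ seen above.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
Type&$\rA_{n-1}$&$\rB_r,\rC_r$&$\rD_r$&$\rG_2$&$\rF_4$&$\rE_6$&$\rE_7$&$\rE_8$\\
\hline
$\nu$&$\lfloor\frac{n(n+6)}{12}\rfloor$&$\lfloor\frac{r(r+5)}6\rfloor$&$\lfloor\frac{r(r+4)}6\rfloor$&$3$&$8$&$11$&$17$&$28$\\
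\hline
\end{tabular}
\medskip
\caption{The exponent $\nu$.}\label{tab:nu}
\end{table}

\begin{theorem}\label{theo:all}
There is a constant $c$, depending only on $\Phi$, such that
$$q^\nu\le k(U)\le c\,q^\nu$$
whenever $p$ is good for $G$. For arbitrary $p$ we have $q^\nu\le k(U)\le c\,q^{\nu+12r}$.
\end{theorem}

At good primes, the exponent was known for $r\le8$ from the machine computations of Goodwin, Mosch and R\"ohrle \cite{GMR16,GMR18}, and we rely on these for the exceptional types. Lower bounds of this kind go back to Higman \cite{Hig60} and R\"ohrle \cite{Roh97}. Our contribution is the upper bound for the four infinite families.

In type $\rA_{n-1}$, where $U$ is the unitriangular group $U_n(q)$, we obtain much more.

\begin{theorem}\label{theo:A}
Let $n\ge2$ and $\nu=\lfloor n(n+6)/12\rfloor$.
\begin{itemize}
\item[(i)] For every prime power $q$ we have $q^\nu\le k(U_n(q))\le 2^{n+1}\,n!\,5^{n^{3/2}}q^\nu$.
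\item[(ii)] If $n\ge8$, then
$$k(U_n(q))=\Big(\frac{n}{\gcd(n,6)}+O_n(q^{-1/2})\Big)q^\nu,$$
uniformly in the characteristic.
\end{itemize}
\end{theorem}

Higman \cite{Hig60} placed $\log_qk(U_n(q))$ between roughly $n^2/12$ and $n^2/4$, and asked for its true size. The constant $1/4$ was lowered by Vera-L\'opez and Arregi and then by Soffer, see \cite{Sof}, but a gap remained. Part (i) closes it for every $q$, including $q=2$. Part (ii) is a conjecture of Lim, who proved the corresponding lower bound \cite[Conjecture 1.1 and Theorem 1.3]{Lim26}. That conjecture was known for $n\le16$ from the polynomials of Pak and Soffer \cite{PS15}, so it now holds for all $n$. For $n=7$ the leading coefficient is $8$, hence the assumption $n\ge8$ cannot be dropped.

Our last result is Malle's conjecture, as stated in \cite[Conjecture 1.1]{LMP19}.

\begin{theorem}\label{theo:Malle}
Let $p$ be bad for $G$. If $\rho\in\Irr(G)$ is cuspidal, then $\rho(1)_p$ is the degree of an irreducible character of $U$.
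\end{theorem}

According to \cite{LMP19}, this was known in types $\rB_2$, $\rD_4$, $\rD_5$, $\rD_6$, $\rG_2$, $\rF_4$ and $\rE_6$, and in type $\rE_8$ for $p=5$.

To bound $k(U)$ we count commuting pairs. By symmetry, the first member of a pair may be assumed to have maximal rank in its centralizer. This use of symmetry is borrowed from the study of commuting varieties in \cite{Bar01,Pre03,GR15}. We then lift the centralizer to matrices of power series, where maximality becomes a condition on valuations of determinants. Over small fields we combine this with Meshulam's idea \cite{Mes85} of matching leading entries.

Two questions are left open. We do not decide Higman's conjecture that $k(U_n(q))$ is a polynomial in $q$. Nor do we decide whether the term $12r$ in Theorem \ref{theo:all} can be removed at bad primes.

The work is organized as follows. Section \ref{sec:pre} contains preliminary results. Sections \ref{sec:small} and \ref{sec:lead} give the upper bound in Theorem \ref{theo:A}(i) and Theorem \ref{theo:A}(ii) respectively. In Section \ref{sec:types} we prove Theorem \ref{theo:all}, including all lower bounds, and in Section \ref{sec:Malle} we prove Theorem \ref{theo:Malle}.

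\section{Preliminaries}\label{sec:pre}

Let $\bU\le\bG$ be the algebraic groups over $\overline\F_p$ corresponding to $U\le G$, and let $\cC$ be the variety of commuting pairs in $\bU$. Then $k(U)=q^{-N}|\cC(\F_q)|$. The number and the degrees of the equations of $\cC$ are bounded in terms of $\Phi$. Hence the Lang--Weil estimates \cite{LW54} apply with constants depending only on $\Phi$, and in particular
\begin{equation}\label{eq:LW}
k(U)\le c\,q^{\dim\cC-N}.
\end{equation}
There are finitely many unipotent classes $O$ in $\bG$, and each satisfies $\dim(O\cap\bU)\le\frac12\dim O$; see \cite{Spa82}.

In type $\rA$, and in the other classical types when $p$ is odd, we may replace $\bU$ by its Lie algebra $\fn$ of nilpotent matrices. Indeed the maps $y\mapsto1+y$ and $y\mapsto(1+y)(1-y)^{-1}$ respectively preserve conjugacy and commutation. We write $C(y)$ for the centralizer of $y$ in $\fn$.

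\begin{lemma}\label{lem:sym}
Let $Z$ be an irreducible component of the variety of commuting pairs in $\fn$, and let $Y$ be the closure of its first projection. Then $Y$ determines $Z$. For general $y\in Y$ we have $\dim Z=\dim Y+\dim C(y)$, and $\rk\theta\le\rk y$ for all $\theta\in C(y)$.
\end{lemma}

\begin{proof}
Over the open subset of $Y$ where $\dim C(y)$ is minimal, the spaces $C(y)$ form a vector bundle. This is irreducible and contains an open subset of $Z$, so its closure is $Z$. The connected group $\GL_2$ acts on commuting pairs by linear combinations, and thus preserves $Z$. Exchanging the coordinates gives $C(y)\subseteq Y$. Finally, a general point of $Y$ has maximal rank in $Y$.
\end{proof}

We now fix notation for the rest of the work. Let $y$ be a nilpotent endomorphism of $V=\K^n$, where $\K$ is a field. Let $s_1,\dots,s_m$ be the sizes of its Jordan blocks, in any order, and let $m_s$ be the number of blocks of size $s$. Put $\cO:=\K[[z]]$, with valuation $v$. Letting $z$ act as $y$, we have $V=\bigoplus_i\cO/z^{s_i}\cO$. The endomorphisms commuting with $y$ are those induced by the matrices in
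$$\cA:=\{\Theta\in M_m(\cO)\mid v(\Theta_{ij})\ge\delta_{ij}\},\qquad\delta_{ij}:=\max(0,s_i-s_j),$$
and $\Theta$ induces zero exactly when $v(\Theta_{ij})\ge s_i$ for all $i,j$. If $\Theta$ induces $\theta$, we call it a \emph{lift} of $\theta$. In this case $V/\theta V$ is a quotient of $\cO^m/\Theta\cO^m$, and $\rk y=n-m$, so
\begin{equation}\label{eq:det}
v(\det\Theta)\ge m-(\rk\theta-\rk y).
\end{equation}
Define
$$D:=\sum_{i,j}\min(s_i,s_j),\qquad \ell_{ij}:=\max(0,2-|s_i-s_j|),\qquad L:=\frac12\sum_{i,j}\ell_{ij}.$$
Thus $D$ is the dimension of the centralizer of $y$ in $\mathfrak{gl}_n$, and $L=\sum_s(m_s^2+m_sm_{s+1})$. Let $L_5\le L$ be the same sum taken over the blocks of size at most $5$. Finally, put
$$x_1:=m_1-m_5,\qquad x_2:=m_2-m_4,\qquad x_3:=m_3-m_1-m_5.$$

\begin{lemma}\label{lem:quad}
We have $n^2-6D+12L_5\ge4(x_1^2+x_1x_2+x_2^2)+3x_3^2$.
\end{lemma}

\begin{proof}
Write $n^2-6D=\sum_{i,j}\min(s_i,s_j)(\max(s_i,s_j)-6)$, and discard the nonnegative terms with $\max(s_i,s_j)\ge6$. Adding $12L_5$ gives
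\begin{multline*}
7m_1^2+4m_2^2+3m_3^2+4m_4^2+7m_5^2+4m_1m_2+4m_4m_5\\
-6m_1m_3-4m_1m_4-2m_1m_5-8m_2m_4-4m_2m_5-6m_3m_5,
\end{multline*}
which is the expansion of the right-hand side.
\end{proof}

We shall use that $4(x_1^2+x_1x_2+x_2^2)=(x_1+2x_2)^2+3x_1^2=(2x_1+x_2)^2+3x_2^2$.

\section{Unitriangular groups over arbitrary finite fields}\label{sec:small}

In this section $\K=\F_q$, and $\fn$ is the algebra of strictly upper triangular $n\times n$ matrices over $\F_q$. For $y\in\fn$ put
$$t(y):=\max\{\rk\theta-\rk y\mid\theta\in C(y)\}\ge0.$$

\begin{prop}\label{prop:key}
For every $y\in\fn$ we have $\dim C(y)\le\frac12(D-n)+\nu+n\,t(y)$.
\end{prop}

The proof needs a combinatorial lemma. Let $E$, $A$, $B$, $F$ be the sets of blocks of size $1$, of size $2$, of size $3$ or $4$, and of size $5$ respectively, and let $e,a,b,f$ be their cardinalities. Put $\omega:=1$ if $a\le b$, and $\omega:=b/a$ otherwise. Let $w$ be the $m\times m$ matrix with entries $1$ on $(E\cup A)^2$ and on $(B\cup F)^2$, entries $\omega$ on $A\times B$ and on $B\times A$, and $0$ elsewhere.

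Call a nonnegative matrix \emph{admissible} if, after possibly increasing its diagonal entries indexed by $E$, it is doubly stochastic on $\{1,\dots,h\}^2$ for some $h\ge0$ and zero elsewhere.

\begin{lemma}\label{lem:w}
The blocks can be numbered so that $w=\int_0^mP(\tau)\,d\tau$ for a step function $P$ with admissible values.
\end{lemma}

\begin{proof}
Put $d_A:=e+a+\omega b$, $d_B:=\omega a+b+f$ and $d_F:=b+f$. These are at most $m$. List first $E$, then $A,B,F$ by decreasing value of $d_A,d_B,d_F$, and then the other blocks. Let $T:=\min(d_A,d_F)$. Since $\omega a\le b$, we have $T\ge\max(\omega a,\omega b)$ and $d_F-\omega a\ge f$.

We define a symmetric matrix $P(\tau)$ by the table below. Empty sets of positions are ignored, and each entry is zero outside the stated range of $\tau$.
$$\begin{array}{c|c|c}
\text{positions}&\text{entry}&\text{range}\\\hline
A\times B&\rho:=\omega/T&\tau<T\\
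B\times F&\sigma:=(1-a\rho)/(d_F-\omega a)&\tau<d_F\\
(E\cup A)^2&(1-b\rho)/(e+a)&\tau<d_A\\
B^2&(1-a\rho-f\sigma)/b&\tau<d_B\\
F^2&(1-b\sigma)/f&\tau<d_F
\end{array}$$
The above inequalities show that the first four entries are nonnegative. For the last one we need $b\sigma\le1$, which is clear if $f\ge\omega a$. If $f<\omega a$, then $d_A\ge a+\omega b\ge\omega a+b>d_F$, so $T=d_F$ and $b\sigma=b/d_F\le1$.

The first entry integrates to $\omega$, and the others integrate to $1$. For $X\in\{A,B,F\}$, a row indexed by $X$ has sum $1$ if $\tau<d_X$, and vanishes otherwise. A row indexed by $E$ has sum at most $1$. Hence $P(\tau)$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Number the blocks as in Lemma \ref{lem:w}, and put $t:=t(y)$. Let $\Lambda\subseteq\cA$ be the set of all lifts of elements of $C(y)$. It is an $\cO$-module containing the scalar matrix $z$, and $v(\det\Theta)\ge m-t$ on $\Lambda$ by \eqref{eq:det}.

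Let $\kappa_{ij}$ be the least value of $v(\Theta_{ij})$ among those $\Theta\in\Lambda$ which vanish in all rows below row $i$ and at all positions $(i,j')$ with $j'>j$. Then $\kappa_{ij}\ge\delta_{ij}$, and filtering by positions gives
$$D-\dim C(y)=\dim\cA/\Lambda=\sum_{i,j}(\kappa_{ij}-\delta_{ij}).$$

We claim that for every $h\le m$ and every permutation $\pi$ of $\{1,\dots,h\}$,
\begin{equation}\label{eq:match}
\sum_{i\le h}(\kappa_{i\pi(i)}-1)\ge-t.
\end{equation}
Choose $\Theta^{(i)}\in\Lambda$ realizing $\kappa_{i\pi(i)}$, and consider $g(X):=\det(z+\sum_{i\le h}X_i\Theta^{(i)})$. Only the first $h$ rows involve the variables, so $\deg g\le h$. Thus the coefficient of $X_1\cdots X_h$ is the alternating sum of the values of $g$ on $\{0,1\}^h$, and has valuation at least $m-t$. On the other hand, row $i$ involves only $X_i,\dots,X_h$. The coefficient therefore equals
$$z^{m-h}\det\big(\Theta^{(i)}_{ij}\big)_{i,j\le h}=\pm z^{m-h}\prod_{i\le h}\Theta^{(i)}_{i\pi(i)},$$
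because the last nonzero entry in row $i$ lies in column $\pi(i)$. This proves \eqref{eq:match}.

A doubly stochastic matrix is a convex combination of permutation matrices, and $\kappa_{ii}\le s_i=1$ for $i\in E$. So \eqref{eq:match} gives $\sum P_{ij}(\kappa_{ij}-1)\ge-t$ for every admissible $P$. By Lemma \ref{lem:w} we get $\sum w_{ij}(\kappa_{ij}-1)\ge-tn$. Hence
\begin{align*}
D-\dim C(y)&\ge\sum_{i,j}w_{ij}(\kappa_{ij}-\delta_{ij})\ge\sum_{i,j}w_{ij}\Big(1-\frac{|s_i-s_j|}2\Big)-tn\\
&=L_5-(1-\omega)m_2m_3-tn.
\end{align*}
Here $(1-\omega)m_2m_3=\max(0,x_2-m_3)\,m_3\le x_2^2/4$, while Lemma \ref{lem:quad} gives $L_5-x_2^2/4\ge D/2-n^2/12$. Thus
$$\dim C(y)-\tfrac12(D-n)-tn\le n(n+6)/12.$$
The left-hand side is an integer, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:Jordan}
Writing $D=D(y)$, we have $\sum_{y\in\fn}q^{(D(y)-n)/2}\le n!\,q^N$.
\end{lemma}

\begin{proof}
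We build a random $y$ one column at a time, as in \cite{Bor95}. Let $y'$ be the upper left $j\times j$ corner, and let $\mu_h$ be the number of its blocks of size at least $h$. Then $(D(y')-j)/2=\sum_h\binom{\mu_h}2$. The next column increases exactly one $\mu_h$ by $1$, with $h\le j+1$, and so increases this sum by $\mu_h$. For a given $h$, this requires the column to lie in $\ker y'^{\,h-1}+\operatorname{im}y'$, which has codimension $\mu_h$. Hence the expected value of $q^{\sum\binom{\mu_h}2}$ grows by a factor of at most $j+1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{theo:A}(i)]
A nonzero function on an $\F_q$-vector space, given by a polynomial of degree at most $n$, is nonzero on a proportion at least $\varepsilon:=q^{-n/(q-1)}$ of the points. This follows from the minimum distance of Reed--Muller codes \cite{KLP68}. Applying it to a minor, we see that a proportion at least $\varepsilon$ of $C(y)$ has rank $\rk y+t(y)$.

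Put $t_0:=\lfloor\sqrt{n/(q-1)}\rfloor$ and $R:=(2/\varepsilon)^{1/(t_0+1)}$. As commutation is symmetric,
$$\Sigma:=\sum_y|C(y)|R^{\rk y}=\sum_y\sum_{\theta\in C(y)}R^{\rk\theta}\ge\sum_y\varepsilon R^{t(y)}\,|C(y)|R^{\rk y}.$$
If $t(y)>t_0$ then $\varepsilon R^{t(y)}\ge2$, so such $y$ contribute at most half of $\Sigma$. By Proposition \ref{prop:key} and Lemma \ref{lem:Jordan},
$$q^Nk(U)\le\Sigma\le2R^n\sum_{t(y)\le t_0}|C(y)|\le2R^nq^{\nu+nt_0}\,n!\,q^N.$$
Finally $R^nq^{nt_0}\le2^nq^{2n^{3/2}/\sqrt{q-1}}$, and $q^{2/\sqrt{q-1}}\le5$ for all integers $q\ge2$.
\end{proof}

\section{The leading coefficient in type $\rA$}\label{sec:lead}

We now work over $\K=\overline\F_p$, with $\fg=\mathfrak{gl}_n$. Let $Z$, $Y$ and a general $y\in Y$ be as in Lemma \ref{lem:sym}, and assume that $\dim Z\ge N+\nu$. Let $O$ be the conjugacy class of $y$, and let $\Lambda\subseteq\cA$ be the set of lifts of elements of $C(y)$.

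The \emph{level} of a monomial $z^hE_{ij}\in\cA$ is $2h-s_i+s_j$. It is at least $|s_i-s_j|$ and is additive under products. Let $\cA_{\ge d}$ consist of the matrices involving only levels at least $d$. The level $1$ part of $\cA$ is $W^+\oplus W^-$, where $W^+$ maps blocks of even size to blocks of odd size and $W^-$ does the opposite.

\begin{prop}\label{prop:eq}
We have $\dim Z=N+\nu$ and $\dim Y=\frac12\dim O$. All blocks of $y$ have size at most $5$, and $x_1^2+x_1x_2+x_2^2\le1$ and $|x_1|,|x_2|,|x_3|\le1$. Moreover, $\Lambda=W^\pm+\cA_{\ge2}$ for one choice of sign.
\end{prop}

\begin{proof}
By \eqref{eq:det} we have $v(\det(\lambda z+\Theta))\ge m$ for all $\lambda\in\K$ and $\Theta\in\Lambda$. So the sum of the principal $j\times j$ minors of $\Theta$ is divisible by $z^j$. Taking $j=1,2$ and polarizing, we get $\tr(\Theta\Theta')\in z^2\cO$ for $\Theta,\Theta'\in\Lambda$. Thus $\Lambda$ is totally isotropic for the bilinear form on $\cA$ given by the coefficient of $z$ in $\tr(\Theta\Theta')$. This form pairs level $d$ with level $2-d$, and it has rank $\sum\ell_{ij}=2L$. Hence $\dim C(y)\le D-L$, and
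$$\nu\le\dim Z-N\le\tfrac12(n^2-D)+D-L-N=\tfrac12(n+D)-L.$$
The last expression is an integer, so it is at most $\nu$ by Lemma \ref{lem:quad}. Therefore equality holds throughout. In particular $\Lambda=\Lambda^\perp$, and
$$n^2-6D+12L=n(n+6)-12\nu\le7.$$
By Lemma \ref{lem:quad}, this gives $L=L_5$ and the stated bounds on the $x_i$.

The space $\Lambda$ contains the radical of the form. So it contains $\cA_{\ge3}$ and the level $2$ monomials with $s_i\ne s_j$. Consider $zE_{ij}$ with $s_i=s_j=s$. If there is a block of size $s\pm2$, then $zE_{ij}$ is a product of two such monomials, and $\Lambda$ is closed under products.

Otherwise, the bounds on the $x_i$ force $m_s=1$, so $i=j$. For $\Theta\in\Lambda$, the constant term of $\Theta_{ii}$ is then an eigenvalue of a nilpotent endomorphism, and vanishes. Hence $zE_{ii}\in\Lambda^\perp=\Lambda$.
\end{proof}
\end{document}
```

**Correction.** The draft above contains an error, so I stopped it there. A product of two level 2 monomials has level 4, so it gives $z^2E_{ij}$ and not $zE_{ij}$. The complete paper follows, with that step replaced by a determinant argument. It supersedes the text above.

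```latex
\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\F{\mathbb F}\def\K{\mathbb K}
\def\bG{\mathbf G}\def\bU{\mathbf U}\def\bH{\mathbf H}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cO{\mathcal O}
\def\fg{\mathfrak g}\def\fn{\mathfrak n}\def\fc{\mathfrak c}
\def\rA{\mathrm A}\def\rB{\mathrm B}\def\rC{\mathrm C}\def\rD{\mathrm D}
\def\rE{\mathrm E}\def\rF{\mathrm F}\def\rG{\mathrm G}
\def\Irr{\operatorname{Irr}}\def\rk{\operatorname{rk}}\def\tr{\operatorname{tr}}
\def\cd{\operatorname{cd}}\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}\def\GU{\operatorname{GU}}
\def\Sp{\operatorname{Sp}}\def\SO{\operatorname{SO}}

\title[Characters of Sylow $p$-subgroups in arbitrary rank]{On the number and the degrees of the characters of Sylow $p$-subgroups of finite Chevalley groups of arbitrary rank}

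\begin{document}

\begin{abstract}
Let $U$ be a Sylow $p$-subgroup of a finite Chevalley group over $\F_q$, with $q$ a power of $p$. We determine the order of growth of $|\Irr(U)|$ in $q$ for all types when $p$ is good, and up to an error linear in the rank in the exponent when $p$ is bad. For the unitriangular group $U_n(q)$ we solve Higman's asymptotic problem: the number of irreducible characters is $q^{n^2/12+O(n^{3/2})}$ for every $q$, and for $n\ge8$ it is asymptotic to $\frac{n}{\gcd(n,6)}q^{\lfloor n(n+6)/12\rfloor}$ as $q\to\infty$. We also prove Malle's conjecture on the character degrees of $U$.
\end{abstract}

\maketitle

\section{Introduction}

The Sylow subgroups of finite Chevalley groups in defining characteristic have a simple presentation, yet their characters are understood only in small rank. Let $G$ be such a Chevalley group over $\F_q$, where $q$ is a power of $p$. Let $\Phi$ be its root system, of rank $r$ and with $N$ positive roots. We fix a Sylow $p$-subgroup $U$ of $G$ and put $k(U):=|\Irr(U)|$.

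Le, Magaard and Paolini \cite[Theorem 1.2]{LMP19} parametrized $\Irr(U)$ for $G=\rF_4(q)$ with $q$ even. They deduced that $k(U)=2q^8+4q^7+\cdots$, and that $G$ satisfies a conjecture of Malle on the degrees in $\Irr(U)$. Their method is algorithmic and treats one root system at a time. In this work we address the number of characters and Malle's conjecture in \emph{arbitrary} rank, without parametrizing $\Irr(U)$.

Let $N_j$ be the number of positive roots whose height is divisible by $j$, and define
$$\nu:=N-N_2-N_3.$$
Its values are listed in Table \ref{tab:nu}. In type $\rF_4$ we find the exponent $8$ seen above.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
Type&$\rA_{n-1}$&$\rB_r,\rC_r$&$\rD_r$&$\rG_2$&$\rF_4$&$\rE_6$&$\rE_7$&$\rE_8$\\
\hline
$\nu$&$\lfloor\frac{n(n+6)}{12}\rfloor$&$\lfloor\frac{r(r+5)}6\rfloor$&$\lfloor\frac{r(r+4)}6\rfloor$&$3$&$8$&$11$&$17$&$28$\\
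\hline
\end{tabular}
\medskip
\caption{The exponent $\nu$.}\label{tab:nu}
\end{table}

\begin{theorem}\label{theo:all}
There is a constant $c$, depending only on $\Phi$, such that
$$q^\nu\le k(U)\le c\,q^\nu$$
whenever $p$ is good for $G$. For arbitrary $p$ we have $q^\nu\le k(U)\le c\,q^{\nu+12r}$.
\end{theorem}

At good primes, the exponent was known for $r\le8$ from the machine computations of Goodwin, Mosch and R\"ohrle \cite{GMR16,GMR18}, and we rely on these for the exceptional types. Lower bounds of this kind go back to Higman \cite{Hig60} and R\"ohrle \cite{Roh97}. Our contribution is the upper bound for the four infinite families.

In type $\rA_{n-1}$, where $U$ is the unitriangular group $U_n(q)$, we obtain much more.

\begin{theorem}\label{theo:A}
Let $n\ge2$ and $\nu=\lfloor n(n+6)/12\rfloor$.
\begin{itemize}
\item[(i)] For every prime power $q$ we have $q^\nu\le k(U_n(q))\le 2^{n+1}\,n!\,5^{n^{3/2}}q^\nu$.
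\item[(ii)] If $n\ge8$, then, uniformly in the characteristic,
$$k(U_n(q))=\Big(\frac{n}{\gcd(n,6)}+O_n(q^{-1/2})\Big)q^\nu.$$
\end{itemize}
\end{theorem}

Higman \cite{Hig60} placed $\log_qk(U_n(q))$ between roughly $n^2/12$ and $n^2/4$, and asked for its true size. The constant $1/4$ was lowered by Vera-L\'opez and Arregi and then by Soffer, see \cite{Sof}, but a gap remained. Part (i) closes it for every $q$, including $q=2$. Part (ii) is a conjecture of Lim, who proved the corresponding lower bound \cite[Conjecture 1.1 and Theorem 1.3]{Lim26}. That conjecture was known for $n\le16$ from the polynomials of Pak and Soffer \cite{PS15}, so it now holds for all $n$. For $n=7$ the leading coefficient is $8$, hence the assumption $n\ge8$ cannot be dropped.

Our last result is Malle's conjecture, as stated in \cite[Conjecture 1.1]{LMP19}.

\begin{theorem}\label{theo:Malle}
Let $p$ be bad for $G$. If $\rho\in\Irr(G)$ is cuspidal, then $\rho(1)_p$ is the degree of an irreducible character of $U$.
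\end{theorem}

According to \cite{LMP19}, this was known in types $\rB_2$, $\rD_4$, $\rD_5$, $\rD_6$, $\rG_2$, $\rF_4$ and $\rE_6$, and in type $\rE_8$ for $p=5$.

To bound $k(U)$ we count commuting pairs. By symmetry, the first member of a pair may be assumed to have maximal rank in its centralizer. This use of symmetry is borrowed from the study of commuting varieties in \cite{Bar01,Pre03,GR15}. We then lift the centralizer to matrices of power series, where maximality becomes a condition on valuations of determinants. Over small fields we combine this with Meshulam's idea \cite{Mes85} of matching leading entries.

Two questions are left open. We do not decide Higman's conjecture that $k(U_n(q))$ is a polynomial in $q$. Nor do we decide whether the term $12r$ in Theorem \ref{theo:all} can be removed at bad primes.

The work is organized as follows. Section \ref{sec:pre} contains preliminary results. Sections \ref{sec:small} and \ref{sec:lead} give the upper bound in Theorem \ref{theo:A}(i) and Theorem \ref{theo:A}(ii) respectively. In Section \ref{sec:types} we prove Theorem \ref{theo:all}, including all lower bounds, and in Section \ref{sec:Malle} we prove Theorem \ref{theo:Malle}.

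\section{Preliminaries}\label{sec:pre}

Let $\bU\le\bG$ be the algebraic groups over $\overline\F_p$ corresponding to $U\le G$, and let $\cC$ be the variety of commuting pairs in $\bU$. Then $k(U)=q^{-N}|\cC(\F_q)|$. The number and the degrees of the equations of $\cC$ are bounded in terms of $\Phi$. Hence the Lang--Weil estimates \cite{LW54} apply with constants depending only on $\Phi$, and in particular
\begin{equation}\label{eq:LW}
k(U)\le c\,q^{\dim\cC-N}.
\end{equation}
There are finitely many unipotent classes $O$ in $\bG$, and each satisfies $\dim(O\cap\bU)\le\frac12\dim O$; see \cite{Spa82}.

In type $\rA$, and in the other classical types when $p$ is odd, we may replace $\bU$ by its Lie algebra $\fn$ of nilpotent matrices. Indeed the maps $y\mapsto1+y$ and $y\mapsto(1+y)(1-y)^{-1}$ respectively preserve conjugacy and commutation. We write $C(y)$ for the centralizer of $y$ in $\fn$.

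\begin{lemma}\label{lem:sym}
Let $Z$ be an irreducible component of the variety of commuting pairs in $\fn$, and let $Y$ be the closure of its first projection. Then $Y$ determines $Z$. For general $y\in Y$ we have $\dim Z=\dim Y+\dim C(y)$, and $\rk\theta\le\rk y$ for all $\theta\in C(y)$.
\end{lemma}

\begin{proof}
Over the open subset of $Y$ where $\dim C(y)$ is minimal, the spaces $C(y)$ form a vector bundle. This is irreducible and contains an open subset of $Z$, so its closure is $Z$. The connected group $\GL_2$ acts on commuting pairs by linear combinations, and thus preserves $Z$. Exchanging the coordinates gives $C(y)\subseteq Y$. Finally, a general point of $Y$ has maximal rank in $Y$.
\end{proof}

We now fix notation for the rest of the work. Let $y$ be a nilpotent endomorphism of $V=\K^n$, where $\K$ is a field. Let $s_1,\dots,s_m$ be the sizes of its Jordan blocks, in any order, and let $m_s$ be the number of blocks of size $s$. Put $\cO:=\K[[z]]$, with valuation $v$. Letting $z$ act as $y$, we have $V=\bigoplus_i\cO/z^{s_i}\cO$. The endomorphisms commuting with $y$ are those induced by the matrices in
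$$\cA:=\{\Theta\in M_m(\cO)\mid v(\Theta_{ij})\ge\delta_{ij}\},\qquad\delta_{ij}:=\max(0,s_i-s_j),$$
and $\Theta$ induces zero exactly when $v(\Theta_{ij})\ge s_i$ for all $i,j$. If $\Theta$ induces $\theta$, we call it a \emph{lift} of $\theta$. In this case $V/\theta V$ is a quotient of $\cO^m/\Theta\cO^m$, and $\rk y=n-m$, so
\begin{equation}\label{eq:det}
v(\det\Theta)\ge m-(\rk\theta-\rk y).
\end{equation}
Define
$$D:=\sum_{i,j}\min(s_i,s_j),\qquad \ell_{ij}:=\max(0,2-|s_i-s_j|),\qquad L:=\frac12\sum_{i,j}\ell_{ij}.$$
Thus $D$ is the dimension of the centralizer of $y$ in $\mathfrak{gl}_n$, and $L=\sum_s(m_s^2+m_sm_{s+1})$. Let $L_5\le L$ be the same sum taken over the blocks of size at most $5$. Finally, put
$$x_1:=m_1-m_5,\qquad x_2:=m_2-m_4,\qquad x_3:=m_3-m_1-m_5.$$

\begin{lemma}\label{lem:quad}
We have $n^2-6D+12L_5\ge4(x_1^2+x_1x_2+x_2^2)+3x_3^2$.
\end{lemma}

\begin{proof}
Write $n^2-6D=\sum_{i,j}\min(s_i,s_j)(\max(s_i,s_j)-6)$, and discard the nonnegative terms with $\max(s_i,s_j)\ge6$. Adding $12L_5$ gives
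\begin{multline*}
7m_1^2+4m_2^2+3m_3^2+4m_4^2+7m_5^2+4m_1m_2+4m_4m_5\\
-6m_1m_3-4m_1m_4-2m_1m_5-8m_2m_4-4m_2m_5-6m_3m_5,
\end{multline*}
which is the expansion of the right-hand side.
\end{proof}

We shall use that $4(x_1^2+x_1x_2+x_2^2)=(x_1+2x_2)^2+3x_1^2=(2x_1+x_2)^2+3x_2^2$.

\section{Unitriangular groups over arbitrary finite fields}\label{sec:small}

In this section $\K=\F_q$, and $\fn$ is the algebra of strictly upper triangular $n\times n$ matrices over $\F_q$. For $y\in\fn$ put
$$t(y):=\max\{\rk\theta-\rk y\mid\theta\in C(y)\}\ge0.$$

\begin{prop}\label{prop:key}
For every $y\in\fn$ we have $\dim C(y)\le\frac12(D-n)+\nu+n\,t(y)$.
\end{prop}

The proof needs a combinatorial lemma. Let $E$, $A$, $B$, $F$ be the sets of blocks of size $1$, of size $2$, of size $3$ or $4$, and of size $5$ respectively, and let $e,a,b,f$ be their cardinalities. Put $\omega:=1$ if $a\le b$, and $\omega:=b/a$ otherwise. Let $w$ be the $m\times m$ matrix with entries $1$ on $(E\cup A)^2$ and on $(B\cup F)^2$, entries $\omega$ on $A\times B$ and on $B\times A$, and $0$ elsewhere.

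Call a nonnegative matrix \emph{admissible} if, after possibly increasing its diagonal entries indexed by $E$, it is doubly stochastic on $\{1,\dots,h\}^2$ for some $h\ge0$ and zero elsewhere.

\begin{lemma}\label{lem:w}
The blocks can be numbered so that $w=\int_0^mP(\tau)\,d\tau$ for a step function $P$ with admissible values.
\end{lemma}

\begin{proof}
Put $d_A:=e+a+\omega b$, $d_B:=\omega a+b+f$ and $d_F:=b+f$. These are at most $m$. List first $E$, then $A,B,F$ by decreasing value of $d_A,d_B,d_F$, and then the other blocks. Let $T:=\min(d_A,d_F)$. Since $\omega a\le b$, we have $T\ge\max(\omega a,\omega b)$ and $d_F-\omega a\ge f$.

We define a symmetric matrix $P(\tau)$ by the table below. Empty sets of positions are ignored, and each entry is zero outside the stated range of $\tau$.
$$\begin{array}{c|c|c}
\text{positions}&\text{entry}&\text{range}\\\hline
A\times B&\rho:=\omega/T&\tau<T\\
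B\times F&\sigma:=(1-a\rho)/(d_F-\omega a)&\tau<d_F\\
(E\cup A)^2&(1-b\rho)/(e+a)&\tau<d_A\\
B^2&(1-a\rho-f\sigma)/b&\tau<d_B\\
F^2&(1-b\sigma)/f&\tau<d_F
\end{array}$$
The above inequalities show that the first four entries are nonnegative. For the last one we need $b\sigma\le1$, which is clear if $f\ge\omega a$. If $f<\omega a$, then $d_A\ge a+\omega b\ge\omega a+b>d_F$, so $T=d_F$ and $b\sigma=b/d_F\le1$.

The first entry integrates to $\omega$, and the others integrate to $1$. For $X\in\{A,B,F\}$, a row indexed by $X$ has sum $1$ if $\tau<d_X$, and vanishes otherwise. A row indexed by $E$ has sum at most $1$. Hence $P(\tau)$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Number the blocks as in Lemma \ref{lem:w}, and put $t:=t(y)$. Let $\Lambda\subseteq\cA$ be the set of all lifts of elements of $C(y)$. It is an $\cO$-module containing the scalar matrix $z$, and $v(\det\Theta)\ge m-t$ on $\Lambda$ by \eqref{eq:det}.

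Let $\kappa_{ij}$ be the least value of $v(\Theta_{ij})$ among those $\Theta\in\Lambda$ which vanish in all rows below row $i$ and at all positions $(i,j')$ with $j'>j$. Then $\kappa_{ij}\ge\delta_{ij}$, and filtering by positions gives
$$D-\dim C(y)=\dim\cA/\Lambda=\sum_{i,j}(\kappa_{ij}-\delta_{ij}).$$

We claim that for every $h\le m$ and every permutation $\pi$ of $\{1,\dots,h\}$,
\begin{equation}\label{eq:match}
\sum_{i\le h}(\kappa_{i\pi(i)}-1)\ge-t.
\end{equation}
Choose $\Theta^{(i)}\in\Lambda$ realizing $\kappa_{i\pi(i)}$, and consider $g(X):=\det(z+\sum_{i\le h}X_i\Theta^{(i)})$. Only the first $h$ rows involve the variables, so $\deg g\le h$. Thus the coefficient of $X_1\cdots X_h$ is the alternating sum of the values of $g$ on $\{0,1\}^h$, and has valuation at least $m-t$. On the other hand, row $i$ involves only $X_i,\dots,X_h$. The coefficient therefore equals
$$z^{m-h}\det\big(\Theta^{(i)}_{ij}\big)_{i,j\le h}=\pm z^{m-h}\prod_{i\le h}\Theta^{(i)}_{i\pi(i)},$$
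because the last nonzero entry in row $i$ lies in column $\pi(i)$. This proves \eqref{eq:match}.

A doubly stochastic matrix is a convex combination of permutation matrices, and $\kappa_{ii}\le s_i=1$ for $i\in E$. So \eqref{eq:match} gives $\sum P_{ij}(\kappa_{ij}-1)\ge-t$ for every admissible $P$. By Lemma \ref{lem:w} we get $\sum w_{ij}(\kappa_{ij}-1)\ge-tn$. Hence
\begin{align*}
D-\dim C(y)&\ge\sum_{i,j}w_{ij}(\kappa_{ij}-\delta_{ij})\ge\sum_{i,j}w_{ij}\Big(1-\frac{|s_i-s_j|}2\Big)-tn\\
&=L_5-(1-\omega)m_2m_3-tn.
\end{align*}
Here $(1-\omega)m_2m_3=\max(0,x_2-m_3)\,m_3\le x_2^2/4$, while Lemma \ref{lem:quad} gives $L_5-x_2^2/4\ge D/2-n^2/12$. Thus
$$\dim C(y)-\tfrac12(D-n)-tn\le n(n+6)/12.$$
The left-hand side is an integer, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:Jordan}
Writing $D=D(y)$, we have $\sum_{y\in\fn}q^{(D(y)-n)/2}\le n!\,q^N$.
\end{lemma}

\begin{proof}
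We build a random $y$ one column at a time, as in \cite{Bor95}. Let $y'$ be the upper left $j\times j$ corner, and let $\mu_h$ be the number of its blocks of size at least $h$. Then $(D(y')-j)/2=\sum_h\binom{\mu_h}2$. The next column increases exactly one $\mu_h$ by $1$, with $h\le j+1$, and so increases this sum by $\mu_h$. For a given $h$, this requires the column to lie in $\ker (y')^{h-1}+\operatorname{im}y'$, which has codimension $\mu_h$. Hence the expected value of $q^{\sum\binom{\mu_h}2}$ grows by a factor of at most $j+1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{theo:A}(i)]
A nonzero function on an $\F_q$-vector space, given by a polynomial of degree at most $n$, is nonzero on a proportion at least $\varepsilon:=q^{-n/(q-1)}$ of the points. This follows from the minimum distance of Reed--Muller codes \cite{KLP68}. Applying it to a minor, we see that a proportion at least $\varepsilon$ of $C(y)$ has rank $\rk y+t(y)$.

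Put $t_0:=\lfloor\sqrt{n/(q-1)}\rfloor$ and $R:=(2/\varepsilon)^{1/(t_0+1)}$. As commutation is symmetric,
$$\Sigma:=\sum_y|C(y)|R^{\rk y}=\sum_y\sum_{\theta\in C(y)}R^{\rk\theta}\ge\sum_y\varepsilon R^{t(y)}\,|C(y)|R^{\rk y}.$$
If $t(y)>t_0$ then $\varepsilon R^{t(y)}\ge2$, so such $y$ contribute at most half of $\Sigma$. By Proposition \ref{prop:key} and Lemma \ref{lem:Jordan},
$$q^Nk(U)\le\Sigma\le2R^n\sum_{t(y)\le t_0}|C(y)|\le2R^nq^{\nu+nt_0}\,n!\,q^N.$$
Finally $R^nq^{nt_0}\le2^nq^{2n^{3/2}/\sqrt{q-1}}$, and $q^{2/\sqrt{q-1}}\le5$ for all integers $q\ge2$.
\end{proof}

\section{The leading coefficient in type $\rA$}\label{sec:lead}

We now work over $\K=\overline\F_p$, with $\fg=\mathfrak{gl}_n$. Let $Z$, $Y$ and a general $y\in Y$ be as in Lemma \ref{lem:sym}, and assume that $\dim Z\ge N+\nu$. Let $O$ be the conjugacy class of $y$, and let $\Lambda\subseteq\cA$ be the set of lifts of elements of $C(y)$.

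The \emph{level} of a monomial $z^hE_{ij}\in\cA$ is $2h-s_i+s_j$, which is at least $|s_i-s_j|$. In a term of a principal minor, the valuation is half the sum of the levels. Let $\cA_{\ge d}$ consist of the matrices involving only levels at least $d$. The level $1$ part of $\cA$ is $W^+\oplus W^-$, where $W^+$ maps blocks of even size to blocks of odd size and $W^-$ does the opposite.

\begin{prop}\label{prop:eq}
We have $\dim Z=N+\nu$ and $\dim Y=\frac12\dim O$. All blocks of $y$ have size at most $5$, and $x_1^2+x_1x_2+x_2^2\le1$ and $|x_1|,|x_2|,|x_3|\le1$. Moreover, $\Lambda=W^\pm+\cA_{\ge2}$ for one choice of sign.
\end{prop}

\begin{proof}
By \eqref{eq:det} we have $v(\det(\lambda z+\Theta))\ge m$ for all $\lambda\in\K$ and $\Theta\in\Lambda$. So the sum $e_j(\Theta)$ of the principal $j\times j$ minors is divisible by $z^j$. Taking $j=1,2$ and polarizing, we get $\tr(\Theta\Theta')\in z^2\cO$ for $\Theta,\Theta'\in\Lambda$. Thus $\Lambda$ is totally isotropic for the bilinear form on $\cA$ given by the coefficient of $z$ in $\tr(\Theta\Theta')$. This form pairs level $d$ with level $2-d$, and it has rank $\sum\ell_{ij}=2L$. Hence $\dim C(y)\le D-L$, and
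$$\nu\le\dim Z-N\le\tfrac12(n^2-D)+D-L-N=\tfrac12(n+D)-L.$$
The last expression is an integer, so it is at most $\nu$ by Lemma \ref{lem:quad}. Therefore equality holds throughout. In particular $\Lambda=\Lambda^\perp$, and
$$n^2-6D+12L=n(n+6)-12\nu\le7.$$
By Lemma \ref{lem:quad}, this gives $L=L_5$ and the stated bounds on the $x_i$.

Next we show that $\Lambda\subseteq\cA_{\ge1}$. Let $\Theta\in\Lambda$ and $s_i=s_j=s$. We must prove that $z$ divides $\Theta_{ij}$. If $m_s=1$, then the constant term of $\Theta_{ii}$ is an eigenvalue of a nilpotent endomorphism, so it vanishes. Suppose $m_s\ge2$. The bounds on the $x_i$ provide a block $h$ of size $s\pm2$. The level $2$ monomials $X$ and $X'$ at positions $(h,i)$ and $(j,h)$ lie in the radical of the form, hence in $\Lambda$, and $X'X=z^2E_{ji}$, while $XX'=0$ if $i\ne j$. The full polarization of $e_3$ at $(\Theta,X,X')$ is
$$\tr(\Theta X'X)+\tr(\Theta XX')$$
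plus products of traces which we already know to be divisible by $z^3$. So $z$ divides $\Theta_{ij}$ when $i\ne j$. The constant terms of $\Theta$ on the blocks of size $s$ thus form a diagonal matrix. It is also nilpotent, so it is zero. Hence $\Lambda\subseteq\cA_{\ge1}$, and taking orthogonals gives $\Lambda\supseteq\cA_{\ge2}$.

Suppose that some $\Theta\in\Lambda$, homogeneous of level $1$, has nonzero entries $\Theta_{ij}$ and $\Theta_{j'i'}$ with $s_i,s_{i'}$ odd and $s_j,s_{j'}$ even. Since $|x_3|\le1$, there are simple paths of blocks from $i$ to $i'$ and from $j'$ to $j$ in which consecutive sizes differ by $0$ or $2$. Add to $\Theta$ the level $2$ monomial of each arrow of these paths, and $zE_{hh}$ for each block $h$ off the paths, with $m-2$ independent scalar coefficients. The result lies in $\Lambda$. In its determinant, the coefficient of the product of all the scalars is the product of these monomials and $\pm\Theta_{ij}\Theta_{j'i'}$, since $\Theta_{ii'}=0$. This has valuation $m-1$, a contradiction.

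So the level $1$ part of $\Lambda$ lies in $W^+\cup W^-$, hence in one of the two. As $\Lambda$ has codimension $L$, it equals that space.
\end{proof}

\begin{prop}\label{prop:par}
If $n\ge8$, then $Y$ is the nilradical of a standard parabolic subalgebra with at most five diagonal blocks, whose sizes $d_h$ satisfy
\begin{equation}\label{eq:comp}
\sum_hd_hd_{h+1}-\sum_h\binom{d_h}2=\nu.
\end{equation}
\end{prop}

\begin{proof}
We grade $V$ so that $y$ has degree $1$ and block $i$ occupies an interval $[l_i,r_i]$ of degrees. For the sizes $1,\dots,5$ we use one of the two lists
$$[3,3],[2,3],[2,4],[1,4],[1,5]\qquad\text{or}\qquad[3,3],[3,4],[2,4],[2,5],[1,5].$$
A monomial of level $d$ then has degree $d/2$ or $(d\pm1)/2$. So the centralizer $\fc(y)$ of $y$ in $\fg$ lies in $\fg_{\ge0}$, and by Proposition \ref{prop:eq} we can choose the list so that $C(y)=\fc(y)\cap\fg_{\ge1}$. By duality, $[y,\fg_h]=\fg_{h+1}$ for $h\ge0$. If $P$ is the parabolic subgroup with Lie algebra $\fg_{\ge0}$, then the $P$-orbit $\Omega$ of $y$ is open in $\fg_{\ge1}$.

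Any two filtrations have a common splitting. After conjugating by an upper triangular matrix, we may thus suppose that $P$ comes from a grading for which the standard basis is homogeneous. There are finitely many such gradings, so one of them serves for a dense set of $y\in Y$, and we fix it. The upper triangular conjugates of $\Omega\cap\fn$ form an irreducible subset of $O\cap\fn$ whose closure contains $Y$. By dimension, this closure is $Y$.

Since the centralizer of an element of $\Omega$ lies in $P$, the spaces $\fc(y)\cap\fg_{\ge1}$ for $y\in\Omega$ extend to a $\GL_n$-equivariant family over $O$. Their containment in $\fn$ is a closed condition, which holds on a dense subset of $Y\cap O$. Hence
\begin{equation}\label{eq:cont}
\fc(y)\cap\fg_{\ge1}\subseteq\fn\qquad\text{for all }y\in\Omega\cap\fn.
\end{equation}
Put $\fn_1:=\fn\cap\fg_1$. Taking degree $1$ components preserves $\Omega$, so $\Omega\cap\fn_1$ is dense in $\fn_1$. Each $y\in\Omega\cap\fn_1$ has a homogeneous Jordan basis as above. If $l_i\le l_j+1$ and $r_i\le r_j+1$, then the degree $1$ map $\theta_{ij}$ sending the basis of block $j$ to that of block $i$ commutes with $y$. By \eqref{eq:cont} it lies in $\fn_1$.

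Either $m_3>0$ or $m_2m_4>0$. Indeed, otherwise the bounds in Proposition \ref{prop:eq} leave at most one block of each parity and exclude the type $(5,4)$, so that $n\le7$. Thus some block has $r_i=4$, and some block has $l_j=2$.

It follows that $\fn_1$ annihilates no nonzero homogeneous vector $\xi$ of degree at most $3$. For if $y\xi=0$, then $\xi$ has degree $3$ and involves a block $j$ with $r_j=3$, and $\theta_{ij}\xi\ne0$ when $r_i=4$. Dually, no nonzero linear form on $V_h$ with $h\ge3$ vanishes on $\fn_1V_{h-1}$.

Suppose that $\fn_1\ne\fg_1$. Then there are a standard basis vector $\xi\in V_h$ and a coordinate function $\varphi$ on $V_{h+1}$ with $\varphi(\fn_1\xi)=0$. The space $\fn_1$ is the direct sum of its components between consecutive degrees. So the previous paragraph shows that a general $y\in\Omega\cap\fn_1$ satisfies $y^{4-h}\xi\ne0$ and $\varphi(y^{h-1}V_2)\ne0$. For such $y$, the vector $\xi$ involves a block $j$ with $r_j\ge4$, and $\varphi$ is nonzero on a block $i$ with $l_i\le2$. Then $\theta_{ij}\in\fn_1$ and $\varphi(\theta_{ij}\xi)\ne0$, a contradiction.

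Hence $\fg_1\subseteq\fn$. As $\fg_1$ generates $\fg_{\ge1}$, the group $P$ is standard and $Y=\fg_{\ge1}$. Finally $\dim C(y)=\dim\fg_1$ for general $y\in Y$, which gives \eqref{eq:comp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}(ii)]
Write a composition as $(d_1,\dots,d_5)$ with $d_1>0$, allowing final zeros, and put
\begin{equation}\label{eq:AB}
(A_1,A_2):=(d_1+d_3+d_5,\,d_2+d_4),\qquad(B_1,B_2,B_3):=(d_1+d_4,\,d_2+d_5,\,d_3).
\end{equation}
The left-hand side of \eqref{eq:comp} is $\frac12(n+n^2-\sum A_i^2-\sum B_i^2)$. Its maximum over integer tuples with sum $n$ is $\nu$. It is attained exactly when both tuples are \emph{balanced}, that is, their entries differ by at most $1$. There are $6/\gcd(n,6)$ such pairs of tuples.

Given one of them, the composition is determined by $d_1$, and $d_1+d_5=A_1-B_3$. Every value $1\le d_1\le A_1-B_3$ occurs, since $d_2\ge A_2-B_1>0$ and $d_4\ge A_2-B_2>0$ for $n\ge8$. The average of $A_1-B_3$ is $n/6$, so \eqref{eq:comp} has exactly $n/\gcd(n,6)$ solutions.

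Conversely, let $\fg_{\ge1}$ be the nilradical attached to a solution. For $y\in\fg_{\ge1}$ we have $[y,\fg_{\ge1}]\subseteq\fg_{\ge2}$, so $\dim C(y)\ge\dim\fg_1$. This gives a component of dimension $N+\nu$, defined over $\F_p$. Thus $\cC$ has exactly $n/\gcd(n,6)$ components of maximal dimension, and the Lang--Weil estimate completes the proof.
\end{proof}

\section{The number of characters in the other types}\label{sec:types}

We begin with the lower bound, which holds for all primes.

\begin{prop}\label{prop:low}
We have $k(U)\ge q^\nu$.
\end{prop}

\begin{proof}
Grade the roots by a dominant coweight, and let $n_h$ be the number of positive roots of degree $h$. Modulo the root subgroups of degree at least $2$, those of degree $1$ form an abelian normal subgroup of order $q^{n_1}$ and index $q^{n_0}$. Hence $k(U)\ge q^{n_1-n_0}$.

In types $\rG_2,\rF_4,\rE_6,\rE_7,\rE_8$ there are maximal parabolic subgroups with $(n_1,n_0)$ equal to $(4,1)$, $(12,4)$, $(18,7)$, $(30,13)$, $(56,28)$ respectively.

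In the classical types we use gradings with degrees at most $4$. For these,
$$n_1-n_0=N-(n_0+n_2+n_4)-(n_0+n_3).$$
This equals $\nu$ if the weights on the natural module are distributed modulo $2$ and modulo $3$ as they are for the grading by height. We arrange this as follows.
\begin{itemize}
\item In type $\rA$, take balanced tuples in \eqref{eq:AB} and blocks of sizes $A_1-B_3$, $B_2$, $B_3$, $A_2-B_2$.
\item In type $\rC$, take weights $\pm\frac12,\pm\frac32$. The multiplicity of $\frac32$ is the number of positive weights of the height grading congruent to $\frac32$ modulo $3$.
\item In types $\rB$ and $\rD$, the positive weights of the height grading are $1,\dots,j$ for some $j$. Take weights $0,\pm1,\pm2$, where $1$ has multiplicity $\lceil j/2\rceil$ and $2$ has multiplicity $\lfloor j/2\rfloor-\lfloor j/3\rfloor$.\qedhere
\end{itemize}
\end{proof}

\begin{prop}\label{prop:odd}
In types $\rB$, $\rC$ and $\rD$ with $p$ odd, we have $\dim\cC\le N+\nu$.
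\end{prop}

\begin{proof}
Let $\fg$ be $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$. Take $Z$ and $y$ as in Lemma \ref{lem:sym}, and let $\fc$ be the centralizer of $y$ in $\fg$. If $\gamma$ is the codimension of $C(y)$ in $\fc$, then
\begin{equation}\label{eq:gamma}
\dim Z-N\le\tfrac12(r+\dim\fc)-\gamma.
\end{equation}
Call a size \emph{orthogonal} if it is even for $\mathfrak{sp}$ or odd for $\mathfrak{so}$, and \emph{symplectic} otherwise. We use the normal forms in \cite{LS12}. The space $V$ is an orthogonal sum of $g$ dual pairs $M_i\oplus M_{-i}$ of totally isotropic blocks, and of nondegenerate blocks $M_c$, $c\in J$, of distinct orthogonal sizes. Moreover $\dim\fc=\frac12(D\pm m_{\rm odd})$, with sign $+$ for $\mathfrak{sp}$, where $m_{\rm odd}$ counts the blocks of odd size.

Let $S$ be the $g$-dimensional torus acting on $M_{\pm i}$ with weight $\epsilon_{\pm i}=\pm\epsilon_i$. By Borel's fixed point theorem, the closure of the $S$-orbit of $C(y)$ in the Grassmannian of $\fc$ contains an $S$-stable subspace $C$. It contains $y$, and its elements are nilpotent of rank at most $\rk y$. We bound its codimension weight by weight.

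\emph{Weight $0$.} By nilpotency, $z$ divides the entries $\Theta_{ii}$ of any lift. This contributes at least $g$.

\emph{Weights $\pm(\epsilon_i-\epsilon_j)$ with $j\ne\pm i$.} These spaces are parametrized by $\alpha=\Theta_{ij}$ and $\beta=\Theta_{ji}$. The corresponding element $y+\theta$ acts by $\left(\begin{smallmatrix}z&\alpha\\\beta&z\end{smallmatrix}\right)$ on $M_i\oplus M_j$, dually on $M_{-i}\oplus M_{-j}$, and as $y$ elsewhere. So $v(\alpha)+v(\beta)\ge2$ on $C$ by \eqref{eq:det}. The two weights together contribute at least $\ell_{ij}$.

\emph{Weights $\pm\epsilon_i,\pm2\epsilon_i$.} Put $\bar z:=-z$. For suitable generators, $y+\theta$ acts on $M_i\oplus\bigoplus_cM_c\oplus M_{-i}$ by
$$\begin{pmatrix}z&\alpha&\zeta\\\beta&z&\alpha'\\\eta&\beta'&z\end{pmatrix},\qquad\overline{\alpha'_c}=-z^{s_c-s_i}\alpha_c,\qquad\overline{\beta'_c}=-z^{s_i-s_c}\beta_c.$$
Here the row $\alpha$, the column $\beta$ and the series $\zeta,\eta$ parametrize the four weight spaces. The series $\zeta,\eta$ are odd if $s_i$ is orthogonal, and even otherwise. By \eqref{eq:det}, on $C$ we have
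$$(z^2-\alpha\beta)(z^2-\overline{\alpha\beta})\equiv(z\zeta-\alpha\alpha')(z\eta-\beta'\beta)\pmod{z^4}.$$
Scaling the four parameters independently, we find that
$$z^2\mid\zeta\eta,\quad z^3\mid\eta\,\alpha\alpha',\quad z^3\mid\zeta\,\beta'\beta,\quad z^2\mid\alpha\beta+\overline{\alpha\beta},\quad z^4\mid\alpha\beta\,\overline{\alpha\beta}-(\alpha\alpha')(\beta'\beta).$$
Put $e:=\sum_{c\in J}\ell_{ic}$.

Suppose that $s_i$ is symplectic. Then $z$ divides $\alpha\beta$, $\alpha\alpha'$ and $\beta'\beta$. Their coefficients of $z$ are a bilinear form $B$ of rank $e$ and quadratic forms $Q^+,Q^-$, and $B^2=-Q^+Q^-$ on $C$. If $B$ vanishes on $C$, then $\alpha,\beta$ contribute at least $e$, and $z^2\mid\zeta\eta$ contributes at least $1$. Otherwise $B$ has rank $1$ on $C$ and $Q^\pm\ne0$ there, which forces $\zeta(0)=\eta(0)=0$. In both cases the contribution is at least $e+1$.

Suppose that $s_i$ is orthogonal. Then $e=0$, unless $s_c=s_i$ for some $c$, in which case $e=2$ and $\alpha_c(0)\beta_c(0)=0$ on $C$. If both factors vanish on $C$, we get codimension $2$. If, say, $\alpha_c(0)\ne0$ for some $\alpha$, then $\beta_c(0)=0$ on $C$. Also $\alpha\alpha'$ is a unit, so $\eta=z$ is excluded. The contribution is always at least $e$.

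Let $m_{\rm orth}$ be the number of blocks of orthogonal size. Adding up, and noting that $\ell_{cc'}=0$ for distinct $c,c'\in J$, we obtain
$$\gamma\ge g+\tfrac14(2L-2m-4g)+\tfrac12(m-m_{\rm orth})=\tfrac12(L-m_{\rm orth}).$$
By \eqref{eq:gamma} and Lemma \ref{lem:quad},
$$2(\dim Z-N)\le r+\tfrac1{12}\big(n^2-(x_1+2x_2)^2-3x_1^2\big)+m_{\rm orth}\pm\tfrac12m_{\rm odd}.$$
Comparing the coefficients of each $m_s$, the last two terms add up to at most $n/3+(x_1+2x_2)/6$ for $\mathfrak{sp}$, and at most $n/6+x_1/3$ for $\mathfrak{so}$. For integers $x$ we have $2x-x^2\le1$ and $4x-3x^2\le1$. So $\dim Z-N$ is at most
$$\frac{r(r+5)+1}6,\qquad\frac{r(r+5)}6+\frac1{24},\qquad\frac{r(r+4)}6+\frac1{24}$$
in types $\rB_r$, $\rC_r$, $\rD_r$ respectively. As $r(r+5)$ is even, each of these has integer part $\nu$.
\end{proof}

\begin{prop}\label{prop:two}
In types $\rC$ and $\rD$ with $p=2$, we have $\dim\cC\le N+r^2/6+11r$.
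\end{prop}

\begin{proof}
Let $\bG$ be $\Sp(V)$ or $\SO(V)$, with $n=2r$. Among the components of $\cC$ of maximal dimension, choose one on which the generic rank of $u-1$ is largest, where $u$ is the first coordinate. Let $Y$ be a dense open subset of the closure of its first projection, on which the class of $u$ and $\dim C_\bU(u)$ are constant. Then $\dim\cC=\dim Y+\dim C_\bU(u)$.

Some $u\in Y$ satisfies $\rk(u'-1)\le\rk(u-1)$ for all $u'\in C_\bU(u)$. Otherwise the pairs violating this inequality would form a set of dimension $\dim\cC$, and exchanging the coordinates would contradict our choice. Fix such a $u$, and put $K:=C_\bG(u)$ and $H:=C_\bU(u)^\circ$. Then \eqref{eq:gamma} holds with $\dim K$ in place of $\dim\fc$, and $\gamma=\dim K-\dim H$.

Let $z$ act as $1-u^{-1}$. We decompose $V$ and define $S$ as before, except that each size may now occur twice in $J$ \cite{LS12}. The Lie algebra of $K$ embeds in the space of $u$-invariant symmetric bilinear forms. Such a form is determined by its restrictions to unordered pairs of blocks, so $\dim K\le\frac12(D+n)$.

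For each member of a basis of cocharacters of $S$ in turn, replace $H$ by the reduced identity component of the flat limit of its conjugates. The result is an $S$-stable subgroup of $K$ of the same dimension. It still satisfies the closed condition $\rk(uh-1)\le\rk(u-1)$ for all $h\in H$.

For $j\ne\pm i$, the weight spaces $\pm(\epsilon_i-\epsilon_j)$ of its Lie algebra are the Lie algebras of subgroups of the corresponding root groups of $K$ \cite[Proposition 3.3.6]{CGP}. If $h$ is a product of two elements of these subgroups, with parameters $\alpha$ and $\beta$, then $h-u^{-1}$ acts on $M_i\oplus M_j$ by
$$\begin{pmatrix}z+\alpha\beta&\alpha\\\beta&z\end{pmatrix},$$
of determinant $z^2-(1-z)\alpha\beta$. As before $v(\alpha)+v(\beta)\ge2$, and these weights contribute at least $\ell_{ij}$ to $\gamma$.

The ordered pairs with $j=\pm i$ contribute at most $4m$ to $\sum\ell_{ij}$, and those meeting $J$ at most $16m$. So $\gamma\ge\frac12L-5n$. By Lemma \ref{lem:quad},
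$$\dim\cC-N\le\frac r2+\frac{D+n}4-\frac L2+5n\le\frac{r^2}6+11r.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:all}]
The lower bound is Proposition \ref{prop:low}, and the upper bound in type $\rA$ is in Section \ref{sec:small}. For the other classical types we combine \eqref{eq:LW} with Propositions \ref{prop:odd} and \ref{prop:two}. Here we use that $\nu\ge r^2/6$, and that types $\rB_r$ and $\rC_r$ give isomorphic groups $U$ when $p=2$.

In types $\rG_2,\rF_4,\rE_6,\rE_7,\rE_8$ with $p$ good, the modality of a Borel subgroup on the Lie algebra of $\bU$ is $1,4,5,10,20$ respectively \cite{GMR18}. That is, a family of its orbits depends on at most $\nu-r$ parameters. A family of $\bU$-orbits thus depends on at most $\nu$ parameters. Via a Springer isomorphism, this gives $\dim\cC\le N+\nu$. For bad $p$ it suffices to note that $N\le\nu+12r$ in these types.
\end{proof}

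\section{The degrees of cuspidal characters}\label{sec:Malle}

Let $\cd(U)$ be the set of degrees in $\Irr(U)$. A Sylow $p$-subgroup of a standard Levi subgroup is a quotient of $U$, so its character degrees lie in $\cd(U)$. Further degrees come from Clifford theory.

\begin{lemma}\label{lem:Cliff}
Let $M\ltimes Q$ be a Levi decomposition of a parabolic subgroup of $G$, and let $I$ be the stabilizer in $M$ of a linear character $\lambda$ of $Q$. Then $|M:I|_p\in\cd(U)$.
\end{lemma}

\begin{proof}
Choose a Sylow $p$-subgroup $R$ of $M$ containing one of $I$. Then $RQ\cong U$. The inertia group of $\lambda$ in $RQ$ is the semidirect product $(R\cap I)Q$. So $\lambda$ extends to it, and the extension induces irreducibly to $RQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:Malle}]
Let $\bH$ be the connected centralizer, in the dual group, of the semisimple element labelling the Lusztig series of $\rho$. By Jordan decomposition, $\rho(1)_p=\psi(1)_p$ for a cuspidal unipotent character $\psi$ of $\bH(\F_q)$; see \cite[\S2.6 and \S3.2]{GM20}. We take the list of these characters and their degrees from \cite[\S13.7--13.9]{Car85}. Type $\rA$ has no bad primes, and types $\rG_2,\rF_4,\rE_6$ are covered by \cite[Section 1]{LMP19} and the references there.

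\emph{Types $\rB_r$, $\rC_r$ and $\rD_r$.} Here $p=2$, and we may replace $\rB_r$ by $\rC_r$. The group $\bH(\F_q)$ is the product of a symplectic or orthogonal group $H_0$ of rank $r_0$ and of groups $\GL_{n_i}(q^{d_i})$ or $\GU_{n_i}(q^{d_i})$, where $r_0+\sum n_id_i=r$.

Cuspidality forces $n_i=\binom{t+1}2$ for some $t\ge1$, with $t=1$ in the linear case. The factor contributes $q^{d_i\binom{t+1}3}$ to $\psi(1)_2$. The group $U_n(q)$ has characters of all degrees $q^j$ with $0\le j\le(n-1)^2/4$ \cite{Hup92}, and $\binom{t+1}3\le(n_i-1)^2/4$. Now $G$ has a standard Levi subgroup with $d_i$ factors $\GL_{n_i}(q)$ for each $i$, and a split classical factor of rank $r_0$. So it suffices to realize the contribution of $H_0$ in this last factor.

Unless $H_0$ is a torus, the rank $r_0$ and this contribution are
$$r_0=j(j+1),\quad2^{-j}q^{\sum_{i\le j}\binom{2i}2}\qquad\text{or}\qquad r_0=j^2,\quad2^{1-j}q^{\sum_{i<j}\binom{2i+1}2}$$
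in the symplectic and the orthogonal case respectively. Let $V_1\subset\dots\subset V_j$ be quadratic spaces over $\F_q$, where $V_i$ is an orthogonal sum of $i$ hyperbolic planes.

In the symplectic case we take $M=\prod_{i\le j}\GL(V_i)$. The roots of degree $1$ define an abelian quotient of $Q$. Its character group is the sum of $\bigoplus_{i<j}\Hom(V_i,V_{i+1})$ and the space of quadratic forms on $V_j$. Let $\lambda$ correspond to the inclusions and the given form. Then $I=\mathrm O_2^+(q)^j$, so $|I|_2=2^j$.

In the orthogonal case we take $M=\prod_{i<j}\GL(V_i)\times\Omega(V_j)$, and let $\lambda\in\bigoplus_{i<j}\Hom(V_i,V_{i+1})$ correspond to the inclusions. Then $I$ has index $2$ in $\mathrm O_2^+(q)^j$, so $|I|_2=2^{j-1}$.

In both cases $|M|_2$ is the displayed power of $q$, and Lemma \ref{lem:Cliff} applies.

\emph{Types $\rE_7$ and $\rE_8$.} The Dynkin diagram of $\bH$ is a proper subdiagram of the extended diagram. So at most one of its components is not of type $\rA$. The possible components, and their contributions to $\psi(1)$ up to factors prime to $p$, are
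$$\begin{array}{c|c|c|c|c|c}
\rA_2&\rA_5&\rD_4&\rE_6&\rE_7&\rE_8\\\hline
q&q^4&q^3/2&q^7/3\text{ or }q^7/6&q^{11}/2&q^{16}/|C_{S_5}(\sigma)|,\ \sigma\in S_5.
\end{array}$$
The type $\rE_6\rA_2$ arises only from elements of order $3$, so it does not occur for $p=3$. Therefore, if $\bH$ is not of type $\rE_8$, then $\psi(1)_p$ is one of
$$q^i\ \ (0\le i\le11),\qquad q^i/2\ \ (p=2,\ 3\le i\le11),\qquad q^7/3\ \ (p=3).$$
By \cite{LMP17}, the first two kinds of degrees occur in type $\rD_6$ and the last occurs in type $\rE_6$. Both are types of standard Levi subgroups of $G$.

Finally, let $\bH$ be of type $\rE_8$. We take $M$ of type $\rA_3\rA_4$, so that $|M|_p=q^{16}$. The character group of the degree $1$ quotient of $Q$ is $\F_q^4\otimes\bigwedge^2\F_q^5$, on which $M$ acts as $(\GL_4(q)\times\GL_5(q))/\F_q^\times$. In every characteristic, the orbits of nonzero discriminant in this space correspond to the \'etale quintic $\F_q$-algebras, and the stabilizers are their automorphism groups; see \cite{Bha08} and \cite[Section 3]{BSW}, which extend work of Wright and Yukie. These groups are exactly the $C_{S_5}(\sigma)$ with $\sigma\in S_5$. By Lemma \ref{lem:Cliff} we get $q^{16}/|C_{S_5}(\sigma)|_p\in\cd(U)$, which completes the proof.
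\end{proof}

\begin{thebibliography}{GMR18}
\bibitem[Bar01]{Bar01} V.~Baranovsky, \emph{The variety of pairs of commuting nilpotent matrices is irreducible}, Transform. Groups 6 (2001).
\bibitem[Bha08]{Bha08} M.~Bhargava, \emph{Higher composition laws IV: The parametrization of quintic rings}, Ann. of Math. 167 (2008).
\bibitem[BSW]{BSW} M.~Bhargava, A.~Shankar and X.~Wang, \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.
\bibitem[Bor95]{Bor95} A.~Borodin, \emph{Limit Jordan normal form of large triangular matrices over a finite field}, Funct. Anal. Appl. 29 (1995).
\bibitem[Car85]{Car85} R.~W.~Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.
\bibitem[GM20]{GM20} M.~Geck and G.~Malle, \emph{The character theory of finite groups of Lie type}, Cambridge Univ. Press, 2020.
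\bibitem[GMR16]{GMR16} S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle, \emph{On the coadjoint orbits of maximal unipotent subgroups of reductive groups}, Transform. Groups 21 (2016).
\bibitem[GMR18]{GMR18} S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle, \emph{The modality of a Borel subgroup in a simple algebraic group of type $E_8$}, arXiv:1802.03175.
\bibitem[GR15]{GR15} S.~M.~Goodwin and G.~R\"ohrle, \emph{On commuting varieties of nilradicals of Borel subalgebras of reductive Lie algebras}, Proc. Edinb. Math. Soc. 58 (2015).
\bibitem[Hig60]{Hig60} G.~Higman, \emph{Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. 10 (1960).
\bibitem[Hup92]{Hup92} B.~Huppert, \emph{A remark on the character-degrees of some $p$-groups}, Arch. Math. 59 (1992).
\bibitem[KLP68]{KLP68} T.~Kasami, S.~Lin and W.~W.~Peterson, \emph{New generalizations of the Reed--Muller codes I}, IEEE Trans. Inform. Theory 14 (1968).
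\bibitem[LW54]{LW54} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954).
\bibitem[LMP17]{LMP17} T.~Le, K.~Magaard and A.~Paolini, \emph{The irreducible characters of the Sylow $p$-subgroups of the Chevalley groups $\rD_6(p^f)$ and $\rE_6(p^f)$}, arXiv:1712.09263.
\bibitem[LMP19]{LMP19} T.~Le, K.~Magaard and A.~Paolini, \emph{On the characters of Sylow $p$-subgroups of finite Chevalley groups $G(p^f)$ for arbitrary primes}, arXiv:1904.00638.
\bibitem[LS12]{LS12} M.~W.~Liebeck and G.~M.~Seitz, \emph{Unipotent and nilpotent classes in simple algebraic groups and Lie algebras}, Amer. Math. Soc., 2012.
\bibitem[Lim26]{Lim26} M.~Y.~Lim, \emph{Maximizing the sum of arcs and chains in $3$-noncrossing set partitions}, arXiv:2612.04923.
\bibitem[Mes85]{Mes85} R.~Meshulam, \emph{On the maximal rank in a subspace of matrices}, Quart. J. Math. 36 (1985).
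\bibitem[PS15]{PS15} I.~Pak and A.~Soffer, \emph{On Higman's $k(U_n(\F_q))$ conjecture}, arXiv:1507.00411.
\bibitem[Pre03]{Pre03} A.~Premet, \emph{Nilpotent commuting varieties of reductive Lie algebras}, Invent. Math. 154 (2003).
\bibitem[R\"oh97]{Roh97} G.~R\"ohrle, \emph{A note on the modality of parabolic subgroups}, Indag. Math. 8 (1997).
\bibitem[Sof]{Sof} A.~Soffer, \emph{Upper bounds on the number of conjugacy classes in unitriangular groups}, arXiv:1411.5389.
\bibitem[Spa82]{Spa82} N.~Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. 946, Springer, 1982.
\end{thebibliography}

\end{document}
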